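\documentclass[reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, enumerate}
\usepackage[left=3cm,right=3cm,top=4cm,bottom=3cm]{geometry}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\eins}{\mathbf{1}}
\newcommand{\IE}{\mathbb{E}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A phase transition for concave transport]{A phase transition for optimal transport to Poisson points with concave cost}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the optimal equivariant allocation from the Lebesgue measure to a Poisson process on $\IR^d$, $d\geq2$, for the cost $|x-y|^\gamma$ with $0<\gamma<1$. We show that the longest transport distance out of a unit cube has a stretched exponential tail if $d+2\gamma>4$, and an infinite moment if $d+2\gamma\leq4$. In dimension three the behaviour therefore changes at $\gamma=1/2$. The stretched exponential bound also holds for every invariant $\gamma$-minimal matching of two Poisson processes.
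\end{abstract}

\maketitle

\section{Introduction}

Let $\eta$ be a Poisson process of unit intensity on $\IR^d$, and let $\xi$ be either the Lebesgue measure or an independent copy of $\eta$. Fix $0<\gamma<1$ and the concave cost $c(x,y)=|x-y|^\gamma$. An equivariant coupling of $\xi$ and $\eta$ is called $\gamma$-minimal if no cyclic exchange of finitely many destinations lowers its cost. For the Lebesgue measure the main example is the optimal allocation of Huesmann and Sturm \cite{HS13}. For two Poisson processes the examples are the invariant $\gamma$-minimal matchings of Holroyd, Janson and W\"astlund \cite{HJW22}.

We ask how far such a coupling moves mass. Let $X$ be the distance travelled by a typical unit of mass, and let $R$ be the longest distance travelled by mass starting in the unit cube. A concave cost favours one long and one short edge over two edges of medium length, so minimality offers no evident protection against long edges. On the line the answer is known:

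\begin{thm}[{\cite[Theorems 2 and 4]{HJW22}}]\label{thm:HJW}
Let $d=1$ and $\gamma<1$. Two independent Poisson processes of unit intensity have a.s.\ a unique $\gamma$-minimal matching. It satisfies $\IE[X^{1/2}]=\infty$ and $\IP(X>r)\leq Cr^{-1/2}$.
\end{thm}

Invariant $\gamma$-minimal matchings exist for $d\geq2$ as well \cite[Theorem 7]{HJW22}, but the question raised there of how their edge lengths behave is answered only on the line. In the plane every equivariant coupling has $\IE[X]=\infty$, see \cite{HP05} and \cite[Theorem 2]{HPPS09}. For $d\geq3$ this obstruction disappears, and there are matchings and allocations with tail $\exp(-r^d/C)$ \cite{HPPS09,MT16}. On the other hand, the stable matching, which is the limiting case $\gamma\to-\infty$ of \cite{HJW22}, has $\IE[X^d]=\infty$ in every dimension \cite{HPPS09}. To our knowledge, it was not known for any $d\geq3$ and any $0<\gamma<1$ whether minimal couplings have light or heavy tails. Our main result decides this for the optimal allocation, for all values of the parameters.

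\begin{thm}\label{thm:main}
Let $d\geq2$ and $0<\gamma<1$, and consider the optimal allocation from the Lebesgue measure to $\eta$. There is $C=C(d,\gamma)<\infty$ such that the following holds.
\begin{enumerate}[(a)]
\item If $d+2\gamma>4$, then for all $r>0$
\begin{equation}\label{eq:main}
\IP(R>r)\leq C\exp(-r^{\theta}/C),\qquad\text{where }\ \theta=\frac{\gamma(d+2\gamma-4)}{d+5\gamma}.
\end{equation}
\item If $d+2\gamma\leq4$, then $\IE[R^{12}]=\infty$. If $d=3$ and $\gamma<1/2$, then moreover
\[
\IP(X>r)\geq C^{-1}r^{-33/(1-2\gamma)}\quad\text{for all }r\geq1.
\]
\end{enumerate}
\end{thm}

Part (a) uses neither finiteness of the cost, nor uniqueness, nor the factor property. We prove it in the following form.

\begin{thm}\label{thm:light}
Let $0<\gamma<1$ and $d+2\gamma>4$. Then \eqref{eq:main} holds for every $\gamma$-minimal equivariant coupling of $\xi$ and $\eta$. In particular, it holds for every invariant perfect $\gamma$-minimal matching of two independent Poisson processes.
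\end{thm}

Since $\IP(X>r)\leq\IE[\xi([0,1)^d)\eins_{R>r}]\leq\sqrt{2\IP(R>r)}$, the bound \eqref{eq:main} carries over to $X$.

The threshold can be guessed from a heuristic in the spirit of \cite{CLPS14}. A cube of side $r$ has an imbalance of order $r^{d/2}$. Exporting it along edges of length $r$ costs $r^{d/2+\gamma}$. Alternatively, all $r^d$ short edges can be given a common drift $r^{1-d/2}$, which should cost $r^d\cdot r^{2-d}=r^2$. The second option is cheaper precisely when $d+2\gamma>4$.

Our setting follows the use of concave costs by Huesmann and M\"uller \cite{HM23}. They single out one coupling by minimizing a concave cost. The minimizer is unique because it can be tested in finite partial transport problems and because $\xi$ does not charge small sets. Two steps of our proofs resemble these ingredients.

For Theorem \ref{thm:light}, let $\phi$ be a dual potential. An edge from $x$ to $x+h$ forces the function $w=\phi-\phi(\cdot+h)$ to take its largest possible value $|h|^\gamma$ at $x$. By strict concavity, $w$ cannot be close to this value at both $x$ and $x+h$, so its high level sets are thin. On a thin set we study a partial transport problem in dual form. We show that its solution hardly depends on the Poisson points, uniformly in the set and in the boundary values. Comparing $\phi$ with its translate then shows that a small increase of the level halves the density of the level set, and we iterate.

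For Theorem \ref{thm:main}(b), we move about $L^{3/2}$ points in each cube of side $L$ without changing the law of $\eta$. The sites that are almost indifferent between two given points form a thin neighbourhood of a surface. H\"ormander-free and elementary, this observation gives a stability inequality for two optimal allocations. If edges were short, the inequality would prevent the two allocations from differing as much as they must.

The finite random matching problem with concave cost is studied in \cite{BB13}, and the structure of optimal maps for concave costs goes back to \cite{GM96}. For powers $p\geq1$, bounds on the longest edge of the finite problem are given in \cite{DMT26}. Stretched exponential tails are also known for the gravitational allocation \cite{CPPR10}, and \cite{AG26} treats minimal matchings for other scale invariant costs. Several of our tools are borrowed. The iteration over level sets is that of De Giorgi and Stampacchia \cite{Sta65}. Comparing a solution with its translates against a concave modulus is familiar from elliptic regularity theory, e.g.\ \cite{IL90}. Controlling an optimizer through convexity and fluctuations of the optimal value is in the spirit of \cite{AW90}, and displacing Poisson points is an argument of Mermin--Wagner type. The coupling in Section \ref{sec:heavy} is related to \cite{Cha19}, and the stability inequality is a finite-difference form of the Hessian of the semi-discrete dual problem, cf.\ \cite{KMT19}.

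\begin{rem}
We determine the threshold, but not the exact tails. The heuristic suggests the exponent $d+2\gamma-4$ in place of $\theta$, and a tail of order $r^{-d/2}$ for $X$ when $d+2\gamma<4$. We prove neither. Our proof of Theorem \ref{thm:main}(b) needs $\xi$ to be the Lebesgue measure, so for matchings the case $d=3$, $\gamma\leq1/2$ remains open.
\end{rem}

\section{Setup and Preliminaries}\label{sec:setup}

We write $|A|$ for the Lebesgue measure of a set $A$, and $\bar B_r$ for the closed ball of radius $r$ around the origin. The letter $C$ denotes finite constants depending only on $d$ and $\gamma$. Since $\gamma<1$, the cost $c$ is a metric. A function $v$ is \emph{$c$-Lipschitz} if $|v(x)-v(y)|\leq c(x,y)$ for all $x,y$. This property is preserved by finite-valued suprema and infima, and by convolution with a compactly supported probability density.

An \emph{equivariant coupling} is a random measure $q$ on $\IR^d\times\IR^d$ with marginals $\xi$ and $\eta$ whose law is invariant under the shifts $(x,y)\mapsto(x+z,y+z)$. It may use additional randomness. It is \emph{$\gamma$-minimal} if a.s.\ its support is $c$-cyclically monotone, that is,
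\[
\sum_{i=1}^kc(x_i,y_i)\leq\sum_{i=1}^kc(x_{i+1},y_i)\qquad\text{for all }(x_1,y_1),\dots,(x_k,y_k)\in\supp q,
\]
where $x_{k+1}=x_1$. For perfect matchings this is the definition in \cite{HJW22}.

By invariance there is a random vector $Z$ with $\IE[q(dx,dy)]=dx\,\IP(x+Z\in dy)$. We set
\[
X=|Z|,\qquad R=\inf\big\{r\geq0:\ q\big(\{(x,y):x\in[0,1)^d,\ |x-y|>r\}\big)=0\big\}.
\]
For a cube $\Lambda$ of side $n$, let $b(\Lambda)=q(\Lambda\times\Lambda^c)+q(\Lambda^c\times\Lambda)$ be the mass crossing its boundary. Since $|\Lambda\setminus(\Lambda+z)|\leq Cn^d\min(1,|z|/n)$, we have
\begin{equation}\label{eq:crossing}
\IE[b(\Lambda)]\leq Cn^d\,\IE[\min(1,X/n)]=o(n^d)\qquad\text{as }n\to\infty.
\end{equation}

The optimal allocation is provided by the following result; see also \cite{H16} and \cite[Theorem 2.1]{HM23}.

\begin{thm}[\cite{HS13}]\label{thm:HS}
Let $d\geq2$, $0<\gamma<1$, and let $\xi$ be the Lebesgue measure. The infimum of $\IE[X^\gamma]$ over equivariant couplings is finite and has a unique minimizer. The minimizer is $\gamma$-minimal and equals $(\mathrm{id},T)_\#\xi$ for a map $T$ that is an equivariant measurable function of $\eta$.
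\end{thm}

The first half of the next lemma is the standard construction of Rockafellar and R\"uschendorf.

\begin{lem}\label{lem:potential}
Let $q$ be a coupling of two non-zero locally finite measures $\xi,\eta$ with $c$-cyclically monotone support. Then there is a $c$-Lipschitz function $\phi:\IR^d\to\IR$, called a potential, with $\phi(x)-\phi(y)=c(x,y)$ on $\supp q$. If $\Lambda$ is a cube and $v$ is $c$-Lipschitz on $\Lambda$ with $|v-\phi|\leq H$ on $\Lambda$, then
\begin{equation}\label{eq:almostopt}
\int_\Lambda(v-\phi)\,d(\xi-\eta)\leq H\,b(\Lambda).
\end{equation}
\end{lem}

\begin{proof}
Fix $(x_0,y_0)\in\supp q$. Let $\phi(z)$ be the infimum of
\[
c(z,y_k)-c(x_k,y_k)+\sum_{i=0}^{k-1}\big(c(x_{i+1},y_i)-c(x_i,y_i)\big)
\]
over $k\geq0$ and $(x_1,y_1),\dots,(x_k,y_k)\in\supp q$. Cyclical monotonicity gives $\phi(x_0)=0$. Hence $\phi$ is finite and $c$-Lipschitz. Appending a pair $(x,y)\in\supp q$ to the chain shows $\phi(y)\leq\phi(x)-c(x,y)$, and the Lipschitz property gives equality.

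The left side of \eqref{eq:almostopt} is the integral of $(v-\phi)(x)\eins_\Lambda(x)-(v-\phi)(y)\eins_\Lambda(y)$ against $q$. This integrand is non-positive on $\supp q\cap(\Lambda\times\Lambda)$, and at most $H$ on pairs crossing the boundary.
\end{proof}

Potentials will only be used for a fixed realization, so we never need to choose them measurably. Finally, we record a special case of Wu's concentration inequality.

\begin{lem}[{\cite[Proposition 3.1]{Wu00}}]\label{lem:Wu}
Let $F$ be an integrable function of a Poisson process whose intensity measure has total mass at most $m$. Suppose that adding one point changes $F$ by at most $\beta$ in absolute value. Then
\[
\IP(F-\IE F>t)\leq\exp\Big(-\frac t{2\beta}\log\Big(1+\frac t{\beta m}\Big)\Big)\leq\exp\Big(-\frac{t^2}{4\beta^2m}\Big)\qquad\text{for }0\leq t\leq\beta m.
\]
\end{lem}

\section{Proof of Theorem \ref{thm:light}}\label{sec:light}

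In this section $\kappa=d+2\gamma-4$ is positive, so that $d\geq3$. We introduce the partial transport problem on a thin set in Subsection \ref{sec:local}, and make the estimates for it uniform in Subsection \ref{sec:uniform}. In Subsection \ref{sec:level} we apply them to the level sets of $w$, and in Subsection \ref{sec:iteration} we iterate.

Fix a vector $h=\rho e_1$ and an integer $K$, and put
\[
\ell=\rho/K,\qquad\delta=(\sqrt d\,\ell)^\gamma,\qquad H=10\rho^\gamma,\qquad s=\delta/\rho^2.
\]
We assume that
\begin{equation}\label{eq:parameters}
K\geq K_0\qquad\text{and}\qquad\ell^\kappa\geq C_0K^{4+3\gamma}.
\end{equation}
Here $K_0\geq2d$ and $C_0\geq1$ are large constants depending on $d$ and $\gamma$; the constants $C$ do not depend on them. Since $\kappa<d$, we have $\ell^d\geq K^4$. Consequently
\begin{equation}\label{eq:consequences}
1\leq\delta\leq\rho^\gamma,\qquad K\leq\rho,\qquad sK\leq\tfrac12,\qquad H\ell^{-d/2}\leq10\delta.
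\end{equation}
A \emph{cell} is a cube $\ell(z+[0,1)^d)$ with $z\in\IZ^d$. A $c$-Lipschitz function oscillates by at most $\delta$ on a cell. Let $\Lambda=[0,n)^d$, where $n>\rho$ is a multiple of $\ell$, and let $M=(n/\ell)^d$ be the number of cells in $\Lambda$. We will let $n\to\infty$ with all other parameters fixed.

\subsection{Partial transport on a thin set}\label{sec:local}

Let $A\subset\Lambda$ be a non-empty union of cells. A \emph{column} of $A$ is a maximal run of consecutive cells of $A$ in direction $e_1$. We call $A$ \emph{thin} if every column has at most $K$ cells. The \emph{cap} of a column is the next cell in direction $e_1$, provided that this cell lies in $\Lambda$. For thin $A$, let $D$ be the union of $A$ and all caps, and let $A^\circ$ be the union of the columns that have a cap. Then
\begin{equation}\label{eq:thin}
|D|\leq2|A|,\qquad|A\setminus A^\circ|\leq\rho n^{d-1},\qquad\dist(x,\Lambda\setminus A)\leq\rho\quad\text{for }x\in D.
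\end{equation}
Define $f=1$ on $A^\circ$, $f=-k$ on the cap of a column with $k$ cells, and $f=0$ elsewhere. Thus $|f|\leq K$ and $\int f_+=\int f_-=|A^\circ|$.

Fix a smooth probability density $\chi$ supported in the unit ball. A \emph{barrier} for $A$ is a pair $G=(G^-,G^+)$ such that $G^\pm$ are convolutions of $c$-Lipschitz functions with $\chi$ and $0\leq G^+-G^-\leq H$ on $D$. The functions $G^\pm$ are $c$-Lipschitz, and their first and second derivatives are bounded by $C$. Let $\mathcal K$ be the set of $c$-Lipschitz functions $v$ on $\IR^d$ with $G^-\leq v\leq G^+$ on $D$. For a finite signed measure $\nu$ on $D$ and $t\in\IR$ we set
\[
V(\nu)=\max_{v\in\mathcal K}\int_D(v-G^-)\,d(\xi-\nu),\qquad\Psi(t)=V(\eta-tf\,dx).
\]
The maximum is attained by the Arzel\`a--Ascoli theorem. This is the dual form of a partial transport problem in which mass may be discarded or supplied at prices given by the barrier. The function $\Psi$ is convex. The next lemma bounds its mean second difference from above.

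\begin{lem}\label{lem:second}
For every deterministic thin set $A$ and every deterministic barrier $G$,
\[
\IE[\Psi(s)+\Psi(-s)-2\Psi(0)]\leq Cs\delta|A|.
\]
\end{lem}

\begin{proof}
We first replace the diffuse perturbation by a change of intensity. Let $a=\pm sf$, so that $|a|\leq1/2$, and let $\eta^a=(1-a_-)\eta+a_+dx$. Then $\eta+a\,dx-\eta^a=a_-(\eta-dx)$. For $v\in\mathcal K$ and a cell $Q\subset D$, the function $v-G^-$ takes values in $[0,H]$ and oscillates by at most $2\delta$ on $Q$. Hence
\[
\Big|\int_Q(v-G^-)\,d(\eta-dx)\Big|\leq H\,|\eta(Q)-\ell^d|+2\delta(\eta(Q)+\ell^d).
\]
The right side does not depend on $v$, and its mean is at most $14\delta\ell^d$ by \eqref{eq:consequences}. As $a_-$ is constant on cells and $\int a_-\leq s|A|$, we get $\IE[V(\eta+a\,dx)]\leq\IE[V(\eta^a)]+14s\delta|A|$.

Construct $\Pi^a$ by deleting each point $y\in\eta$ with probability $a_-(y)$ and adding an independent Poisson process of intensity $a_+$. Then $\Pi^a$ is a Poisson process of intensity $1+a$, independent of $\xi$, and $\IE[\Pi^a\mid\xi,\eta]=\eta^a$. Since $V$ is a supremum of affine functions, Jensen's inequality gives
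\begin{equation}\label{eq:jensen}
\IE[\Psi(s)+\Psi(-s)]\leq\IE[V(\Pi^{sf})+V(\Pi^{-sf})]+28s\delta|A|.
\end{equation}

Next we realize these two intensities by moving the points of $\eta$. On the union of a column and its cap, let $F$ be the primitive of $f$ in direction $e_1$ that vanishes at the bottom of the column. It also vanishes at the top of the cap. Put $F=0$ on the rest of $D$. Then $0\leq F\leq\rho$, and the maps $\Theta_\pm(y)=y\pm sF(y)e_1$ are bijections of $D$ with Jacobians $1\pm sf$. Write $y_\pm=\Theta_\pm^{-1}(y)$, and let $\eta_\pm$ be the image of $\eta|_D$ under $y\mapsto y_\pm$. Then $(\xi,\eta_\pm)$ has the law of $(\xi,\Pi^{\pm sf}|_D)$. From $y_\pm-y=\mp sF(y_\pm)e_1$, $|f|\leq K\leq\rho$ and $s^2\rho^2=s\delta$ we obtain
\begin{equation}\label{eq:displacement}
|y_\pm-y|^2\leq s\delta,\qquad|y_++y_--2y|=s|F(y_-)-F(y_+)|\leq2s\delta.
\end{equation}
Concavity of $t\mapsto t^{\gamma/2}$ gives $|z+z'|^\gamma\leq|z|^\gamma+\frac\gamma2|z|^{\gamma-2}(2z\cdot z'+|z'|^2)$ for $z\neq0$. With \eqref{eq:displacement} this yields, for $x\in D$ and $y\in\eta\cap D$,
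\begin{equation}\label{eq:semiconcave}
\tfrac12\big(c(x,y_+)+c(x,y_-)\big)\leq c(x,y)+e(x),\qquad e(x)=2s\delta\Big(1+\sum_{y'\in\eta,\ |x-y'|<1}|x-y'|^{\gamma-2}\Big).
\end{equation}
Because $\xi$ is independent of $\eta$ and $|z|^{\gamma-2}$ is locally integrable, $\IE[\int_De\,d\xi]\leq Cs\delta|A|$.

Let $v_\pm\in\mathcal K$ attain $V(\eta_\pm)$, and define
\[
v(z)=\max\Big(G^-(z),\ \sup_{x\in D}\big[\tfrac12(v_++v_-)(x)-e(x)-c(x,z)\big]\Big).
\]
The supremum is at most $\frac12(v_++v_-)(z)$, so $v\in\mathcal K$. Taking $x=z$ shows $v\geq\frac12(v_++v_-)-e$ on $D$. At a point $z=y\in\eta\cap D$, the supremum is at most $\frac12(v_+(y_+)+v_-(y_-))$, by \eqref{eq:semiconcave} and the Lipschitz property of $v_\pm$. Moreover $|G^-(y_+)+G^-(y_-)-2G^-(y)|\leq Cs\delta$ by \eqref{eq:displacement}, and $v_\pm\geq G^-$ on $D$. Therefore
\[
(v-G^-)(y)\leq\tfrac12\big[(v_+-G^-)(y_+)+(v_--G^-)(y_-)\big]+Cs\delta.
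\]
Using $v$ as a competitor for $V(\eta)$, we find
\[
\Psi(0)=V(\eta)\geq\tfrac12\big(V(\eta_+)+V(\eta_-)\big)-\int_De\,d\xi-Cs\delta\,\eta(D).
\]
Taking expectations and inserting \eqref{eq:jensen} completes the proof.
\end{proof}

\subsection{Uniformity in the set and in the boundary values}\label{sec:uniform}

For a thin set $A$ and a $c$-Lipschitz function $u$ on $\IR^d$, define the envelopes
\begin{equation}\label{eq:envelopes}
g^-(x)=\sup_{z\in\Lambda\setminus A}\big(u(z)-c(x,z)\big),\qquad g^+(x)=\inf_{z\in\Lambda\setminus A}\big(u(z)+c(x,z)\big).
\end{equation}
They are $c$-Lipschitz and satisfy $g^-\leq u\leq g^+$, with equality on $\Lambda\setminus A$. By \eqref{eq:thin}, $g^+-g^-\leq2\rho^\gamma$ on $D$.

\begin{lem}\label{lem:net}
For every thin set $A$ with $N$ cells there is a deterministic family $\mathcal G(A)$ of at most $(CKM/N)^{2N}$ barriers with the following property. For every $c$-Lipschitz function $u$ there is $G\in\mathcal G(A)$ such that, after adding a suitable constant to $u$,
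\begin{equation}\label{eq:net}
g^\pm\leq G^\pm\leq g^\pm+8\delta\quad\text{on }D.
\end{equation}
\end{lem}

\begin{proof}
Enumerate the cells of $\Lambda$ so that consecutive cells share a face. Let $x_1,\dots,x_{N'}$ be the centres of the cells of $D$ in this order, where $N'\leq2N$. Let $j_i$ be the difference between the positions of $x_{i+1}$ and $x_i$ in the enumeration. Then $|x_{i+1}-x_i|\leq j_i\ell$ and $\sum_ij_i\leq M$.

Normalize $u$ by $g^-(x_1)=0$, and call the integers $\lfloor g^\pm(x_i)/\delta\rfloor$ the code of $u$. Given the entry for $g^-(x_i)$, there are at most $2j_i+3\leq5j_i$ possibilities for the entry for $g^-(x_{i+1})$. There are at most $2K^\gamma+2\leq4K$ possibilities for the entry for $g^+(x_i)$. Since $j\leq(M/N)e^{jN/M}$, the number of codes is at most
\[
(4K)^{2N}\prod_i5j_i\leq(4K)^{2N}(5M/N)^{2N}e^N.
\]
For each code that occurs, fix one pair of envelopes $\hat g^\pm$ having this code, and put $G^\pm=\hat g^\pm*\chi+4\delta$. If $u$ has the same code, then $|g^\pm-\hat g^\pm|\leq3\delta$ on $D$. Also $|\hat g^\pm*\chi-\hat g^\pm|\leq1\leq\delta$. This proves \eqref{eq:net}. Finally $0\leq G^+-G^-\leq2\rho^\gamma+2\leq H$ on $D$, so $G$ is a barrier.
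\end{proof}

Let $\Omega_n$ be the event that
\begin{equation}\label{eq:good}
\Psi(t)-\Psi(0)\leq\IE[\Psi(t)-\Psi(0)]+s\delta|A|
\end{equation}
holds for $t=\pm s$, for all thin $A\subset\Lambda$ with at least $2^{-K^\gamma}M$ cells, and for all $G\in\mathcal G(A)$.

\begin{lem}\label{lem:good}
If $C_0$ is large enough, then $\IP(\Omega_n)\to1$ as $n\to\infty$.
\end{lem}

\begin{proof}
Fix $A$ with $N$ cells, a barrier $G$, and $t=\pm s$. The variable $\Psi(t)-\Psi(0)$ is a function of the Poisson points in $D$, whose total intensity is at most $4|A|$. Adding one point changes it by at most $2H$. Since $s\delta\leq1$, Lemma \ref{lem:Wu} shows that \eqref{eq:good} fails with probability at most $\exp(-N(s\delta)^2\ell^d/(64H^2))$. By \eqref{eq:parameters},
\[
\frac{(s\delta)^2\ell^d}{H^2}=\frac{\delta^4\ell^d}{100\rho^{4+2\gamma}}\geq\frac{\ell^\kappa}{100K^{4+2\gamma}}\geq\frac{C_0}{100}K^\gamma.
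\]
For $N\geq2^{-K^\gamma}M$, the number of pairs $(A,G)$ is at most $(eM/N)^N(CKM/N)^{2N}\leq\exp(CK^\gamma N)$. For large $C_0$ we obtain $\IP(\Omega_n^c)\leq\sum_{N\geq2^{-K^\gamma}M}2e^{-N}$, which tends to zero.
\end{proof}

\subsection{Level sets}\label{sec:level}

Let $q$ be a $\gamma$-minimal equivariant coupling with potential $\phi$. We mark with a tilde all objects belonging to the translate of $(\xi,\eta,q)$ by $-h$. The pair $(\tilde\xi,\tilde\eta)$ has the same law as $(\xi,\eta)$, and $\phi(\cdot+h)$ is a potential for $\tilde q$. Put
\[
w(x)=\phi(x)-\phi(x+h).
\]
Then $w\leq\rho^\gamma$, and $w$ oscillates by at most $2\delta$ on a cell. Let $A_m$ be the union of the cells in $\Lambda$ on which $\sup w>m$, and let $N(m)$ be their number. Strict concavity of the cost enters through the inequality
\[
w(x)+w(x+h)=\phi(x)-\phi(x+2h)\leq2^\gamma\rho^\gamma.
\]
It shows that for $m\geq m_0:=2^{\gamma-1}\rho^\gamma+2\delta$, the set $A_m$ cannot contain both a cell $Q$ and the cell $Q+h$. Hence $A_m$ is thin or empty.

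\begin{prop}\label{prop:level}
There is $C_1=C_1(d,\gamma)$ such that on $\Omega_n\cap\tilde\Omega_n$, for all $m\geq m_0$ with $N(m)\geq2^{-K^\gamma}M$,
\[
\int_\Lambda(w-m)_+\,dx\leq C_1\delta|A_m|+\frac Hs\big(b(\Lambda)+\tilde b(\Lambda)\big)+\rho^{1+\gamma}n^{d-1}.
\]
\end{prop}

\begin{proof}
Write $A=A_m$, $u=\phi(\cdot+h)$ and $u'=\phi-m$. Thus $u$ is a potential for $\tilde q$, $u'$ is a potential for $q$, and $u'-u=w-m$. Let $g^\pm$ be the envelopes \eqref{eq:envelopes} of $u$. After adding a constant to $\phi$, we can choose $G\in\mathcal G(A)$ satisfying \eqref{eq:net}. Since $u'\leq u$ on $\Lambda\setminus A$, we have $u'\leq g^+$ everywhere. On the caps, $g^-=g^+=u$. Set $\mu=\xi-\eta$ and $\tilde\mu=\tilde\xi-\tilde\eta$. We construct two almost optimal elements of $\mathcal K$, one for each environment.

Let $v$ attain $\Psi(0)$ and put $S=\max(v,u')$. Then $S\in\mathcal K$, and $S-v=(u'-v)_+$ vanishes on the caps. Consider the function equal to $\min(u',v)$ on $A$ and to $u'$ on $\Lambda\setminus A$. It is $c$-Lipschitz on $\Lambda$, because $v(x)\geq g^-(x)\geq u'(z)-c(x,z)$ for $x\in A$ and $z\in\Lambda\setminus A$. It differs from $u'$ by at most $H$. By \eqref{eq:almostopt} we get $\int_D(u'-v)_+\,d\mu\geq-Hb(\Lambda)$, that is,
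\begin{equation}\label{eq:S}
\int_D(S-G^-)\,d\mu\geq\Psi(0)-Hb(\Lambda).
\end{equation}

Let $\tilde v$ attain $\tilde\Psi(0)$ and put $\tilde S=\min(\tilde v,u+8\delta)$. Then $\tilde S\in\mathcal K$ by \eqref{eq:net}, and $\tilde v-\tilde S=(\tilde v-8\delta-u)_+$ vanishes on the caps. Consider the function equal to $\max(u,\tilde v-8\delta)$ on $A$ and to $u$ on $\Lambda\setminus A$. It lies between $u$ and $g^+$. Hence it is $c$-Lipschitz on $\Lambda$ and differs from $u$ by at most $H$. Now \eqref{eq:almostopt} gives
\begin{equation}\label{eq:Stilde}
\int_D(\tilde S-G^-)\,d\tilde\mu\geq\tilde\Psi(0)-H\tilde b(\Lambda).
\end{equation}

Use $S$ as a competitor for $\Psi(s)$ and $\tilde S$ as a competitor for $\tilde\Psi(-s)$, and add the two inequalities. By \eqref{eq:S} and \eqref{eq:Stilde},
\[
s\int_D(S-\tilde S)f\,dx\leq\big[\Psi(s)-\Psi(0)\big]+\big[\tilde\Psi(-s)-\tilde\Psi(0)\big]+H\big(b(\Lambda)+\tilde b(\Lambda)\big).
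\]
For deterministic $(A,G)$, the functions $\Psi$ and $\tilde\Psi$ have the same expectation. So on $\Omega_n\cap\tilde\Omega_n$, by \eqref{eq:good} and Lemma \ref{lem:second}, the two square brackets sum to at most $Cs\delta|A|$.

It remains to bound the left side from below. On $A$ we have $w\geq m-2\delta$, and therefore $S-\tilde S\geq w-m-8\delta\geq(w-m)_+-10\delta$. On the caps, $|S-\tilde S|\leq G^+-G^-\leq8\delta$. Consequently
\[
\int_D(S-\tilde S)f\,dx\geq\int_{A^\circ}(w-m)_+\,dx-18\delta|A|.
\]
The function $(w-m)_+$ vanishes on $\Lambda\setminus A$ and is at most $\rho^\gamma$. By \eqref{eq:thin}, its integral over $A\setminus A^\circ$ is at most $\rho^{1+\gamma}n^{d-1}$, and the claim follows.
\end{proof}

\subsection{Iteration}\label{sec:iteration}

\begin{proof}[Proof of Theorem \ref{thm:light}]
By \eqref{eq:crossing} and Lemma \ref{lem:good}, the following holds with probability tending to one as $n\to\infty$. The event $\Omega_n\cap\tilde\Omega_n$ occurs, and the last two terms in Proposition \ref{prop:level} sum to at most $\delta2^{-K^\gamma}n^d$. We work on this event.

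Let $\Delta=(2C_1+4)\delta$. On $A_{m+\Delta}$ we have $w-m\geq\Delta-2\delta$. If $m\geq m_0$ and $N(m)\geq2^{-K^\gamma}M$, then Proposition \ref{prop:level} yields
\[
(2C_1+2)\,\delta\,N(m+\Delta)\leq(C_1+1)\,\delta\,N(m).
\]
Thus each step of size $\Delta$ halves $N$, until $N$ falls below $2^{-K^\gamma}M$.

Put $\alpha=(1+2^{\gamma-1})/2$, which lies strictly between $2^{\gamma-1}$ and $1$. Recall that $\delta=d^{\gamma/2}\rho^\gamma K^{-\gamma}$. If $K_0$ is large and $a_1=a_1(d,\gamma)\in(0,1)$ is small, then $J=\lfloor a_1K^\gamma\rfloor$ satisfies $m_0+J\Delta\leq\alpha\rho^\gamma$. Since $N$ is non-increasing and $J\leq K^\gamma$, we conclude that
\begin{equation}\label{eq:density}
N(\alpha\rho^\gamma)\leq2^{-J}M.
\end{equation}

Choose $\epsilon=\epsilon(\gamma)>0$ with $(1-\epsilon)^\gamma-\epsilon^\gamma>\alpha$. For a Borel set $Q$, let $E_h(Q)$ be the event that $q$ gives positive mass to $\{(x,y):x\in Q,\ |y-x-h|\leq\epsilon\rho\}$. If a pair $(x,y)$ in this set belongs to $\supp q$, then
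\[
w(x)\geq c(x,y)-c(y,x+h)>\alpha\rho^\gamma.
\]
By \eqref{eq:density}, with probability tending to one, $E_h(Q)$ occurs for at most $2^{-J}M$ of the cells $Q\subset\Lambda$. Stationarity gives $\IP(E_h(Q))\leq2^{-J}$ for every cube $Q$ that is a translate of a cell.

For large $\rho$ we now choose $K=\lfloor a_2\rho^{\kappa/(d+5\gamma)}\rfloor$. Since $\kappa+4+3\gamma=d+5\gamma$, condition \eqref{eq:parameters} holds if $a_2=a_2(d,\gamma)>0$ is small. Then $J\geq\rho^\theta/C-1$. A rotation preserves the law of $(\xi,\eta)$ and maps $q$ to a $\gamma$-minimal equivariant coupling. Also, any unit cube fits into a translate of a cell once $\ell\geq\sqrt d$. Hence for every $h\in\IR^d\setminus\{0\}$,
\[
\IP\big(E_h([0,1)^d)\big)\leq C\exp(-|h|^\theta/C).
\]
The annulus $\{r\leq|z|\leq2r\}$ is covered by $C$ balls of radius $\epsilon r$ with centres $h$ in the annulus. Summing over these centres and over the scales $r,2r,4r,\dots$ proves \eqref{eq:main}.
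\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:heavy}

Part (a) follows from Theorems \ref{thm:light} and \ref{thm:HS}. For $d=2$, part (b) follows from $\IE[R]\geq\IE[X]=\infty$, see \cite{HP05}. It remains to treat $d=3$ and $\gamma\leq1/2$. From now on $\xi$ is the Lebesgue measure on $\IR^3$. We prove the stability inequality in Subsection \ref{sec:stability}, apply it to a perturbed copy of $\eta$ in Subsection \ref{sec:coupling}, and conclude in Subsection \ref{sec:conclusion}.

\subsection{Stability of optimal allocations}\label{sec:stability}

Let $T$ and $T'$ be the optimal allocations to two configurations $\eta$ and $\eta'$, with potentials $\phi$ and $\phi'$. Put $W=\phi'-\phi$. For a.e.\ $x$, with $y=Tx$ and $y'=T'x$, the properties of the potentials give
\begin{equation}\label{eq:slab}
\phi'(y')-\phi'(y)\leq c(x,y)-c(x,y')\leq\phi(y')-\phi(y).
\end{equation}
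The two bounds differ by $W(y)-W(y')$. In particular, $W(Tx)-W(T'x)\geq0$ for a.e.\ $x$.

\begin{lem}\label{lem:stability}
Let $r\geq1$, and let $B$ be a Borel set on which $|Tx-x|\leq r$ and $|T'x-x|\leq r$ a.e. Suppose that, up to null sets, $T$ and $T'$ take at most $k$ and $k'$ values on $B$, respectively. Then
\[
\Big(\int_B|Tx-T'x|\,dx\Big)^2\leq Cr^5kk'\int_B\big(W(Tx)-W(T'x)\big)\,dx.
\]
\end{lem}

\begin{proof}
For $y\neq y'$, let $m_{yy'}=|\{x\in B:Tx=y,\ T'x=y'\}|$. Assume $m_{yy'}>0$, so that $|y-y'|\leq2r$. In the coordinates $a=|x-y|$ and $a'=|x-y'|$, the volume element of $\IR^3$ is $2\pi aa'\,da\,da'/|y-y'|$. By \eqref{eq:slab}, the difference $a^\gamma-a'^\gamma$ is confined to an interval of length $W(y)-W(y')$. For fixed $a'$, this confines $a\in[0,r]$ to a set of length at most $r^{1-\gamma}(W(y)-W(y'))/\gamma$. Hence
\[
m_{yy'}\leq Cr^4\,\frac{W(y)-W(y')}{|y-y'|},\qquad\text{and so}\qquad m_{yy'}^2|y-y'|^2\leq Cr^5m_{yy'}\big(W(y)-W(y')\big).
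\]
Now sum over the at most $kk'$ pairs and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Moving points within large cubes}\label{sec:coupling}

Fix an integer $L\geq1$ and a number $\lambda\geq0$. Partition $\IR^3$ into the cubes $L(z+[0,1)^3)$, and cut each of them into two halves by a plane orthogonal to $e_1$. Call such a cube $Q$ \emph{marked} if the numbers of points of $\eta$ in its two halves are different and differ by at least $\lambda L^{3/2}$. Let $N_Q$ be the absolute value of this difference if $Q$ is marked, and $N_Q=0$ otherwise.

In each marked cube, independently, choose $N_Q$ points uniformly from the fuller half and move them to independent uniform positions in the other half. Call the result $\eta'$. This operation exchanges the two counts on a symmetric event, and given the new counts the points are i.i.d.\ uniform in each half. So $\eta'$ is again a Poisson process of unit intensity. The optimal allocations $T,T'$ to $\eta,\eta'$ have the same law, and $(\eta,\eta',T,T')$ is stationary under $L\IZ^3$.

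Let $B$ range over the unit cubes $z+[0,1)^3$, $z\in\IZ^3$. Suppose we are given random sets $B^*\subset B$ and random numbers $Y_B\geq1$, jointly $L\IZ^3$-stationary with $(\eta,\eta')$. We call them \emph{admissible} if each $B^*$ satisfies the hypotheses of Lemma \ref{lem:stability} with $r^5kk'\leq Y_B$.

\begin{lem}\label{lem:energy}
Let $Q=[0,L)^3$. For admissible $(B^*,Y_B)$ and every event $E$,
\[
\IE\Big[\eins_E\sum_{B\subset Q}\int_{B^*}|Tx-T'x|\,dx\Big]\leq C\big(L^\gamma\,\IE[N_Q]\big)^{1/2}\Big(\IE\Big[\eins_E\sum_{B\subset Q}Y_B\Big]\Big)^{1/2}.
\]
\end{lem}

\begin{proof}
Let $\Lambda=[0,n)^3$ with $n$ a multiple of $L$. Normalize $W(0)=0$, so that $|W(z)|\leq2|z|^\gamma$. Since $T$ pushes the Lebesgue measure to $\eta$,
\[
\Big|\int_\Lambda W(Tx)\,dx-\int_\Lambda W\,d\eta\Big|\leq\mathcal E_n:=Cn^\gamma b(\Lambda)+2\int_\Lambda|Tx-x|^\gamma\eins_{Tx\notin\Lambda}\,dx.
\]
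As in \eqref{eq:crossing}, $\IE[\mathcal E_n]\leq Cn^3\,\IE[(n^\gamma+X^\gamma)\min(1,X/n)]$. The last integrand is at most $2X^\gamma$ and tends to zero. Since $\IE[X^\gamma]<\infty$, we get $\IE[\mathcal E_n]=o(n^3)$. The same holds for $T'$, with an error $\mathcal E_n'$.

Points are moved only within cubes of side $L$, so $\int_\Lambda W\,d(\eta-\eta')\leq CL^\gamma\sum_{Q'\subset\Lambda}N_{Q'}$, where $Q'$ runs over these cubes. Lemma \ref{lem:stability} and the positivity of $W(Tx)-W(T'x)$ now give
\[
\sum_{B\subset\Lambda}\frac1{Y_B}\Big(\int_{B^*}|Tx-T'x|\,dx\Big)^2\leq CL^\gamma\sum_{Q'\subset\Lambda}N_{Q'}+C(\mathcal E_n+\mathcal E_n').
\]
The potentials no longer appear. Take expectations, divide by $(n/L)^3$ and let $n\to\infty$. This yields
\[
\IE\Big[\sum_{B\subset Q}\frac1{Y_B}\Big(\int_{B^*}|Tx-T'x|\,dx\Big)^2\Big]\leq CL^\gamma\,\IE[N_Q],
\]
and the claim follows from the Cauchy--Schwarz inequality.
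\end{proof}

On the other hand, the two allocations must differ substantially. If $Q=[0,L)^3$ is marked, let $\psi(z)$ be the distance from $z$ to the complement of the half of $Q$ that is fuller in $\eta$. If $Q$ is not marked, let $\psi=0$. Then $\psi$ is $1$-Lipschitz, $0\leq\psi\leq L$, and $\psi$ vanishes outside $Q$. Given the counts, each removed point is uniform in the fuller half, while $\psi$ vanishes at the added points. Hence, with an absolute constant $a_0>0$,
\begin{equation}\label{eq:flux}
a_0L\,\IE[N_Q]=\IE\int\psi\,d(\eta-\eta')=\IE\int_{\IR^3}\big(\psi(Tx)-\psi(T'x)\big)\,dx.
\end{equation}

\subsection{Conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}(b) for $d=3$]
Let $\gamma\leq1/2$, and suppose for a contradiction that $\IE[R^{12}]<\infty$. For a unit cube $B$, let $R_B$ be the essential supremum of $|Tx-x|$ on $B$, and put
\[
k_B=\eta(B+\bar B_{R_B}),\qquad U_B=(1+R_B)^{11}+k_B^{11/3}.
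\]
Define $U_B'$ in the same way from $\eta'$. Then $B^*=B$ and $Y_B=U_B+U_B'$ are admissible. The variable $\sup_{t\geq0}\eta(B+\bar B_t)/(1+t)^3$ has moments of all orders. By H\"older's inequality, $\bar U:=\IE[U_B]$ is finite. It does not depend on $L$ or $\lambda$.

Let $E$ be the event that $Q$ is marked. For $x\in Q$, the integrand on the right of \eqref{eq:flux} is at most $\eins_E|Tx-T'x|$. For $x\notin Q$ it is at most $|Tx-x|\eins_{Tx\in Q}$, and
\[
\IE\int_{Q^c}|Tx-x|\eins_{Tx\in Q}\,dx=\IE\big[|Z|\cdot|(Q-Z)\setminus Q|\big]\leq CL^2\,\IE[X^2]\leq CL^2\,\IE[R^2].
\]
Together with Lemma \ref{lem:energy}, this gives
\begin{equation}\label{eq:critical}
a_0L\,\IE[N_Q]\leq C\big(L^\gamma\,\IE[N_Q]\big)^{1/2}\Big(\IE\Big[\eins_E\sum_{B\subset Q}(U_B+U_B')\Big]\Big)^{1/2}+CL^2\,\IE[R^2].
\end{equation}
Fix $\lambda>0$ and let $L\to\infty$. If $\mathcal N$ is a standard normal variable, the central limit theorem gives
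\[
\IP(E)\to p_\lambda:=\IP(|\mathcal N|\geq\lambda),\qquad L^{-3/2}\,\IE[N_Q]\to e_\lambda:=\IE[|\mathcal N|\eins_{|\mathcal N|\geq\lambda}]\geq\lambda p_\lambda.
\]
Since $T$ is a factor of $\eta$, the mean ergodic theorem shows that $L^{-3}\sum_{B\subset Q}U_B\to\bar U$ in $L^1$. The averages of $U_B'$ have the same law, so they converge to $\bar U$ in $L^1$ as well. Divide \eqref{eq:critical} by $L^{5/2}$. The first term on the right then carries the factor $L^{\gamma/2-1/4}\leq1$, and in the limit
\[
a_0e_\lambda\leq C(e_\lambda p_\lambda\bar U)^{1/2}.
\]
Thus $\lambda\leq e_\lambda/p_\lambda\leq C\bar U$ for every $\lambda>0$, which is impossible. Hence $\IE[R^{12}]=\infty$.

Now let $\gamma<1/2$. Take $\lambda=0$, so that $L^{3/2}/C\leq\IE[N_Q]\leq L^{3/2}$. For $1\leq r\leq L$, put
\[
B^*=\{x\in B:|Tx-x|\leq r,\ |T'x-x|\leq r\},\qquad Y_B=r^5\big(1+\eta(B+\bar B_r)\big)\big(1+\eta'(B+\bar B_r)\big).
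\]
These are admissible, and $\IE[Y_B]\leq Cr^{11}$. Let $\hat Q$ be the union of $Q$ and its $26$ neighbours. The integrand on the right of \eqref{eq:flux} is at most $\min(L,|Tx-T'x|)\eins_{Tx\in Q}$. If $Tx\in Q$ and $|Tx-x|\leq r$, then $x\in\hat Q$. So the integral is at most
\[
L\,\big|\{x:Tx\in Q,\ |Tx-x|>r\}\big|+L\,\big|\{x\in\hat Q:|T'x-x|>r\}\big|+\sum_{B\subset\hat Q}\int_{B^*}|Tx-T'x|\,dx.
\]
The first two terms have total expectation $28L^4\,\IP(X>r)$. Lemma \ref{lem:energy} and stationarity bound the third, and we arrive at
\[
L^{5/2}\leq CL^4\,\IP(X>r)+Cr^{11/2}L^{9/4+\gamma/2}.
\]
Choose $L=\lceil C_2r^{22/(1-2\gamma)}\rceil$, with $C_2=C_2(\gamma)\geq1$ so large that the last term is at most $L^{5/2}/2$. Then $\IP(X>r)\geq L^{-3/2}/C\geq r^{-33/(1-2\gamma)}/C$.
\end{proof}

\begin{thebibliography}{CPPR10}

\bibitem[AG26]{AG26}
O.~Angel and N.~Gadhiwala.
\newblock Unbalanced minimal matchings for measurable scale invariant costs on $\mathbb R^d$.
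\newblock {\em arXiv:2609.19426}, 2026.

\bibitem[AW90]{AW90}
M.~Aizenman and J.~Wehr.
\newblock Rounding effects of quenched randomness on first-order phase transitions.
\newblock {\em Comm. Math. Phys.}, 130(3):489--528, 1990.

\bibitem[BB13]{BB13}
F.~Barthe and C.~Bordenave.
\newblock Combinatorial optimization over two random point sets.
\newblock In {\em S\'eminaire de Probabilit\'es XLV}, volume 2078 of {\em Lecture Notes in Math.}, pages 483--535. Springer, 2013.

\bibitem[Cha19]{Cha19}
S.~Chatterjee.
\newblock A general method for lower bounds on fluctuations of random variables.
\newblock {\em Ann. Probab.}, 47(4):2140--2171, 2019.

\bibitem[CLPS14]{CLPS14}
S.~Caracciolo, C.~Lucibello, G.~Parisi, and G.~Sicuro.
\newblock Scaling hypothesis for the {E}uclidean bipartite matching problem.
\newblock {\em Phys. Rev. E}, 90:012118, 2014.

\bibitem[CPPR10]{CPPR10}
S.~Chatterjee, R.~Peled, Y.~Peres, and D.~Romik.
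\newblock Gravitational allocation to {P}oisson points.
\newblock {\em Ann. of Math. (2)}, 172(1):617--671, 2010.

\bibitem[DMT26]{DMT26}
M.~D'Achille, F.~Mattesini, and D.~Trevisan.
\newblock Concentration for random {E}uclidean combinatorial optimization.
\newblock {\em arXiv:2602.21851}, 2026.

\bibitem[GM96]{GM96}
W.~Gangbo and R.~J. McCann.
\newblock The geometry of optimal transportation.
\newblock {\em Acta Math.}, 177(2):113--161, 1996.

\bibitem[HJW22]{HJW22}
A.~E. Holroyd, S.~Janson, and J.~W\"astlund.
\newblock Minimal matchings of point processes.
\newblock {\em Probab. Theory Related Fields}, 184(1-2):571--611, 2022.

\bibitem[HM23]{HM23}
M.~Huesmann and B.~M\"uller.
\newblock Transportation of random measures not charging small sets.
\newblock {\em arXiv:2303.00504}, 2023.

\bibitem[HP05]{HP05}
A.~E. Holroyd and Y.~Peres.
\newblock Extra heads and invariant allocations.
\newblock {\em Ann. Probab.}, 33(1):31--52, 2005.

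\bibitem[HPPS09]{HPPS09}
A.~E. Holroyd, R.~Pemantle, Y.~Peres, and O.~Schramm.
\newblock Poisson matching.
\newblock {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 45(1):266--287, 2009.

\bibitem[HS13]{HS13}
M.~Huesmann and K.-T. Sturm.
\newblock Optimal transport from {L}ebesgue to {P}oisson.
\newblock {\em Ann. Probab.}, 41(4):2426--2478, 2013.

\bibitem[Hue16]{H16}
M.~Huesmann.
\newblock Optimal transport between random measures.
\newblock {\em Ann. Inst. Henri Poincar\'e Probab. Stat.}, 52(1):196--232, 2016.

\bibitem[IL90]{IL90}
H.~Ishii and P.-L. Lions.
\newblock Viscosity solutions of fully nonlinear second-order elliptic partial differential equations.
\newblock {\em J. Differential Equations}, 83(1):26--78, 1990.

\bibitem[KMT19]{KMT19}
J.~Kitagawa, Q.~M\'erigot, and B.~Thibert.
\newblock Convergence of a {N}ewton algorithm for semi-discrete optimal transport.
\newblock {\em J. Eur. Math. Soc.}, 21(9):2603--2651, 2019.

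\bibitem[MT16]{MT16}
R.~Mark\'o and \'A.~Tim\'ar.
\newblock A {P}oisson allocation of optimal tail.
\newblock {\em Ann. Probab.}, 44(2):1285--1307, 2016.

\bibitem[Sta65]{Sta65}
G.~Stampacchia.
\newblock Le probl\`eme de {D}irichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus.
\newblock {\em Ann. Inst. Fourier}, 15(1):189--257, 1965.

\bibitem[Wu00]{Wu00}
L.~Wu.
\newblock A new modified logarithmic {S}obolev inequality for {P}oisson point processes and several applications.
\newblock {\em Probab. Theory Related Fields}, 118(3):427--438, 2000.

\end{thebibliography}
\end{document}
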